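\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\nxt}{\operatorname{next}}

\title{One Logarithm Is Almost Enough:\\ Nearly Tight Bounds for Non-Uniform Buy-at-Bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In non-uniform multicommodity \emph{buy-at-bulk}, we are given an undirected graph with costs and lengths, and $k$ demand pairs. We seek a subgraph minimizing its cost plus the demand-weighted distances between the pairs. Chekuri et al.\ (FOCS 2006) gave an $O(\log^4 k)$-approximation, which Kortsarz and Nutov improved to $O(\log^3 n)$ for polynomial demands. Andrews (FOCS 2004) proved $\Omega(\log^{1/2-\epsilon} n)$ hardness. The correct power of the logarithm remained open.

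We show that this power is $1$. We give a deterministic polynomial-time $O(\log k\log\log k)$-approximation for arbitrary demands, even with costs on vertices. We also prove that, even with costs on edges, the problem is $\Omega(\log k/\log\log k)$-hard to approximate unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$. Both bounds carry over to bicriteria approximation of length-constrained Steiner forest. The algorithm, like that of Busch et al.\ (FOCS 2023), combines additive-error aggregation with sparse partitions, and uses the sparsity of each round to shrink the error of the next.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

Suppose that an operator must carry traffic between many pairs of sites. Opening a link has a one-time price, and each unit of traffic on the link then has a running price. The one-time prices reward routes that share links, while the running prices reward routes that are short. Balancing the two is the buy-at-bulk problem of Salman et al.\ \cite{SCRS97}.

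In a real network the two prices need not be related: a link may be expensive to open and cheap to use, or the reverse. This leads to the \emph{non-uniform} problem.

\begin{definition}[Non-Uniform Multicommodity Buy-at-Bulk]
The input is an undirected graph $G=(V,E)$ with costs $c:V\to\mathbb{R}_{\ge0}$ and lengths $\ell:E\to\mathbb{R}_{\ge0}$, and $k$ pairs $p=(s_p,t_p)$ with demands $\delta_p>0$. The goal is a subgraph $H\subseteq G$ minimizing
\[
c(H)+\sum_p \delta_p\cdot d_H(s_p,t_p),
\]
where $c(H)$ is the total cost of the vertices of $H$ and $d_H$ is the $\ell$-distance in $H$.
\end{definition}

\noindent The classical version places costs on edges. It reduces to the above by subdividing each edge.\footnote{Lengths on vertices can also be allowed, by moving half of each vertex's length to each incident edge. The formulation with a subadditive price function on each edge or vertex is equivalent to ours up to a constant factor; see \cite{CHKS10,KN11}.}

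When all pairs share a sink, an $O(\log k)$-approximation has been known since 2000 \cite{MMP08,CKN01}. General pairs have proved much harder. The first nontrivial ratio, due to Charikar and Karagiozova \cite{CK05}, was $\exp(O(\sqrt{\log n\log\log n}))$ for unit demands. Chekuri, Hajiaghayi, Kortsarz and Salavatipour \cite{CHKS10} obtained $O(\log^4 k)$, and Kortsarz and Nutov \cite{KN11} obtained $O(\log^3 n)$ for polynomially bounded demands. To our knowledge these are the best ratios so far, and the best hardness for edge costs is the $\Omega(\log^{1/2-\epsilon}n)$ of Andrews \cite{And04}. So the power of the logarithm was only known to lie between $1/2$ and $4$.

\begin{quote}\textit{We determine the approximability of non-uniform multicommodity buy-at-bulk up to a factor of $O((\log\log k)^2)$: it is $\log^{1\pm o(1)}k$.}\end{quote}

\noindent Table~\ref{tab:results} compares our bounds with earlier ones. The rest of this section states them formally, together with the two intermediate results behind the algorithm.

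\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|}
\hline
 & \textbf{Earlier} & \textbf{This work} & \textbf{Thm.}\\ \hline
Ratio, arbitrary demands & $O(\log^4k)$ \cite{CHKS10} & $O(\log k\log\log k)$ & \ref{thm:main}\\ \hline
Ratio, polynomial demands & $O(\log^3n)$ \cite{KN11} & $O(\log k\log\log k)$ & \ref{thm:main}\\ \hline
Hardness, edge costs & $\Omega(\log^{1/2-\epsilon}n)$ \cite{And04} & $\Omega(\log k/\log\log k)$ & \ref{thm:hard}\\ \hline
Hardness, vertex costs & $\Omega(\log k)$ \cite{KR95,RS97} & -- & --\\ \hline
\end{tabular}
\caption{Bounds for non-uniform multicommodity buy-at-bulk. Our lower bound also holds with $n=|V|$ in place of $k$.}\label{tab:results}
\end{table}

\subsection{Nearly Tight Bounds for Buy-at-Bulk}

Our algorithm comes within a $\log\log k$ factor of the single-sink ratio. For vertex costs it is therefore optimal up to this factor, since that version contains set cover.

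\begin{theorem}\label{thm:main}
Non-uniform multicommodity buy-at-bulk has a deterministic polynomial-time $O(\log k\log\log k)$-approximation. The guarantee holds against the natural flow LP.
\end{theorem}

\noindent Chekuri and Jain \cite{CJ24} gave the first poly-logarithmic bound on the integrality gap of this LP for edge costs. Theorem~\ref{thm:main} improves that bound as well. We complement it with the following.

\begin{theorem}\label{thm:hard}
There is a constant $\epsilon>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$, no polynomial-time algorithm approximates non-uniform multicommodity buy-at-bulk within $\epsilon\log k/\log\log k$. This holds for edge costs and equal demands. Under the same assumption, no polynomial-time algorithm approximates length-constrained Steiner forest within this factor in both cost and length.
\end{theorem}

\subsection{Length-Constrained Networks via Aggregation and Sparse Partitions}

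We derive Theorem~\ref{thm:main} from a stronger statement, which controls the distance of every pair separately.

\begin{definition}[Length-Constrained Steiner Forest]
Each pair $p$ has a bound $L_p>0$ instead of a demand. A \emph{solution} is a subgraph $H$ with $d_H(s_p,t_p)\le L_p$ for all $p$. A \emph{fractional solution} is a vector $x\in\mathbb{R}_{\ge0}^V$ together with, for each $p$, a distribution over $s_p$--$t_p$ paths of length at most $L_p$ that visits each vertex $v$ with probability at most $x_v$. Its cost is $\sum_v c_vx_v$.
\end{definition}

\noindent Throughout, $J:=\lceil\log k\rceil$. For an integer $r\ge2$ we write $S_r:=\lceil\log_rJ\rceil$.

\begin{theorem}\label{thm:lc}
Given an integer $2\le r\le J$ and an explicit fractional solution of cost $Z$, one can compute in deterministic polynomial time a subgraph $H$ with
\[
c(H)\le O(S_r\log k)\cdot Z\qquad\text{and}\qquad d_H(s_p,t_p)\le O(rS_r\log k)\cdot L_p\quad\text{for all }p.
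\]
If no fractional solution is given, the same holds with $Z$ the cost of an optimal solution.
\end{theorem}

\noindent For $r=2$ both factors are $O(\log k\log\log k)$. For $r=\lceil J^{\epsilon}\rceil$ with constant $\epsilon>0$, the cost factor is $O(\log k)$ and the length factor is $O(\log^{1+\epsilon}k)$.

Our algorithm resembles the universal Steiner tree construction of Busch, Chen, Filtser, Hathcock, Hershkowitz and Rajaraman \cite{BCFHHR23}. They divide the task of coarsening a clustering between two tools. \emph{Cluster aggregation} sends everything to some portal, with no control over which one, at an additive error $\beta$. A \emph{dangling net} supplies sparsity $\tau$, and works at a scale large enough to absorb that error. If the net has padding parameter $\alpha$, the resulting clusters have diameter proportional to $\alpha\beta$.

We have a similar division of labor, but we need an aggregation whose error can be lowered by paying for it. A \emph{terminal} is one end of one pair, so there are $2k$ terminals, and several may sit at the same vertex.

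\begin{definition}[Aggregation of Budget $B$]\label{dfn:agg}
An aggregation consists of a subgraph $H_0$ containing all terminals, a unit $\theta>0$, and sets of terminals $N_1,\dots,N_J$, called \emph{portals}, such that:
\begin{itemize}
\item \textbf{Budget:} $c(H_0)\le B$ and $\sum_j 2^j\theta\,|N_j|\le B$.
\item \textbf{Classes:} each pair $p$ either has $d_{H_0}(s_p,t_p)\le L_p$, or has a \emph{class} $j\in\{1,\dots,J\}$ and an $s_p$--$t_p$ path $P_p$ of length at most $L_p$ and cost at most $2^j\theta$.
\item \textbf{Additive Error:} for each terminal $a$ of a class-$j$ pair $p$ and each integer $h\ge2$, there is a polynomial-time computable walk $R_h(a)$, called a \emph{ramp}, whose cost outside $H_0$ is at most $2^{j-h+1}\theta$ and for which $d_{H_0\cup R_h(a)}(a,N_j)\le 9h\cdot L_p$.
\end{itemize}
\end{definition}

\noindent Informally, we can afford about one class-$j$ path per portal of $N_j$. A terminal that pays a $2^{-h}$ fraction of the price of such a path gets within $O(h)\cdot L_p$ of a portal. Our reduction turns this into a network.

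\begin{theorem}\label{thm:reduction}
Suppose that every $L_p$ is an integer power of $5$. Given an aggregation of budget $B$ and an integer $2\le r\le J$, one can compute in polynomial time a subgraph $H$ with $c(H)\le(11S_r+5)B$ and $d_H(s_p,t_p)\le O(rS_r\log k)\cdot L_p$ for all $p$.
\end{theorem}

\subsection{Aggregation from Fractional Solutions}

The remaining ingredient is an aggregation whose budget is only a logarithmic factor above the LP.

\begin{theorem}\label{thm:agg}
Suppose that every $L_p$ is an integer power of $5$. Given an explicit fractional solution of cost $Z$, one can compute in polynomial time an aggregation of budget $O(Z\log k)$.
\end{theorem}

\noindent We prove both theorems from scratch. Their roles parallel those of the reduction and the cluster aggregation in \cite{BCFHHR23}.

\subsection{Additional Related Work}

\subsubsection{Uniform and Single-Sink Buy-at-Bulk}
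When all edges have the same price function up to scaling, tree embeddings give an $O(\log n)$-approximation \cite{AA97,FRT04}. The non-uniform single-sink algorithm of \cite{MMP08} repeatedly matches terminals and keeps one from each matched pair. It was derandomized and made LP-relative in \cite{CKN01}. That case is $\Omega(\log\log n)$-hard to approximate \cite{CGNS08}.

\subsubsection{Length-Constrained Network Design}
For a single source, Marathe et al.\ \cite{MRS98} lose $O(\log k)$ in both cost and length. For general pairs, poly-logarithmic bicriteria bounds follow from junction trees \cite{CHKS10}, hop-constrained tree embeddings \cite{HHZ21,Fil21} and hop-constrained oblivious routing \cite{CJ24}. Recent work gives bounds for planar inputs \cite{CJ26,HHJK26}.

\subsubsection{Sparse Partitions and Spanners}
Growing balls and keeping one edge between each two adjacent clusters goes back to Awerbuch \cite{Awe85}. To treat many length scales with linearly many edges we contract stars between scales, an idea used for spanners by Le and Solomon \cite{LS22}; see also \cite{MPVX15}. Bounding the size of a net by packing moats is standard \cite{IW91,AKR95}. Handling expensive vertices through a separate covering problem is in the spirit of \cite{NPS11}.

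\section{Overview of Challenges and Intuition}

\subsection{Reducing Networks to Aggregation and Sparse Partitions}

\paragraph*{Previous Approach.} The algorithms of \cite{CHKS10,KN11} repeatedly buy a \emph{junction tree}, which routes many pairs through one root at a low cost per pair. Logarithms are lost in showing that such a tree exists, in finding it, and in covering all pairs by such trees. These losses multiply.

\paragraph*{Our Approach.} Suppose that all pairs have the same bound $L$ and the same class. Merging terminals in doubling steps moves every terminal to a portal at distance $\beta L$, where $\beta\approx\log k$ is the number of steps. The pairs now form a graph on the portals, and we can afford only $O(1)$ edges of this graph per portal. A spanner that sparse has stretch $\alpha\approx\log k$, and each of its hops has length about $\beta L$. So we end at $\alpha\beta L\approx L\log^2k$. This is the same product as in \cite{BCFHHR23}.

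We instead fix $\alpha\approx(\log k)/\beta$, so that $\alpha\beta\approx\log k$. Partitioning the portals into clusters of radius $\alpha$ leaves about $\tau=2^{\beta/2}$ adjacent cluster pairs per portal. Since we need this sparsity only on average, ball growing can take the place of a dangling net. We buy a tree inside each cluster, and keep one \emph{original} pair between each two adjacent clusters.

There are too many kept pairs to buy. However, there are only $\tau$ of them per portal, so each can pay a $1/\tau$ fraction of its price for a ramp. The ramp skips all but the last $\log\tau$ doubling steps. Hence the next round has error $\beta/2$, and after $\log\log k$ rounds we are done. Each discarded pair relies on at most one kept pair, so the $O(L\log k)$ detours of the rounds add rather than multiply.

\subsection{Aggregation from Fractional Solutions}

All classes must share one sequence of doubling steps, since a separate sequence for each class would cost another logarithm. This creates two competing requirements. A terminal should follow only terminals whose length bound is no larger than its own. It should also follow only terminals whose class is no smaller than its own, or else it gets stranded. We meet the first requirement by the order in which we choose portals. We meet the second by electing a leader for each length scale. Star contraction lets us pay for the leaders of all scales at once.

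\subsection{The Lower Bound}

As in \cite{And04}, we start from Label Cover, make many copies of each label, and give every pair random routes through these copies. Random routes have few short cycles, so a pair with a short path should have bought one of its own routes. The difficulty is that the routes of a single pair always form short cycles. A solution can use these to walk around an unbought edge, and such bypasses can be nested. We make each route cross a constant number of independent copies of the same label. A bypass of one copy must then get across all the others, and an expansion argument shows that bypasses add little to what was bought.

\section{Notation, Conventions and Preliminaries}

\paragraph*{General.} Logarithms are base $2$ unless stated otherwise. We assume $k\ge4$; for smaller $k$ each pair can be connected separately. To \emph{buy} a walk is to add its vertices and edges to the current subgraph. The cost of a walk \emph{outside} a set is the total cost of its vertices not in that set. The distance between two terminals is the distance between their vertices.

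\paragraph*{Sparse Partitions.} We use ball growing in the following form.

\begin{lemma}[\cite{Awe85}]\label{lem:ball}
For any $\tau\ge2$, the nodes of an $m$-node multigraph can be partitioned in polynomial time into clusters such that each cluster is spanned by a tree of depth at most $\log_\tau m$, and at most $(\tau-1)m$ pairs of clusters are adjacent.
\end{lemma}
\begin{proof}
Pick a node of the remaining graph, and let $B(\rho)$ be its ball of radius $\rho$ in that graph. Take the least $\rho$ with $|B(\rho+1)|\le\tau|B(\rho)|$, and remove $B(\rho)$ as a cluster. Then $\tau^\rho\le m$. Every later cluster adjacent to this one contains a node of $B(\rho+1)\setminus B(\rho)$, and there are at most $(\tau-1)|B(\rho)|$ such nodes.
\end{proof}

\paragraph*{Star Contraction.} The next lemma lets us treat each length scale separately at no asymptotic cost.

\begin{lemma}\label{lem:star}
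Let $\Gamma$ be an $m$-node multigraph, possibly with loops, whose edge weights are integer powers of $5$. One can compute a set $F$ of at most $m$ edges and, for each weight $L$ that occurs, a partition $\calP_L$ of the nodes such that:
\begin{enumerate}
\item any two nodes in one part of $\calP_L$ are joined by a path in $F$ of total weight at most $L$;
\item call a part of $\calP_L$ \emph{busy} if some edge of weight $L$ has exactly one end in it; then the number of busy parts, summed over all $L$, is at most $2m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Process the weights in increasing order, starting from singletons. Given $\calP_L$, the busy parts and the weight-$L$ edges between them form a graph without isolated nodes. An inclusion-minimal edge cover of this graph is a union of disjoint stars, each with at least two nodes. Add its edges to $F$ and merge each star to obtain the next partition.

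A path inside a merged part crosses at most three old parts and two star edges. Its weight is thus at most $5L$, which is at most the next weight. Each edge of $F$ lowers the number of parts by one, so $|F|\le m$. Each step lowers the number of parts by at least half the number of busy parts, which gives the second property.
\end{proof}

\paragraph*{Hitting Set and Label Cover.} We use two published results as black boxes.

\begin{theorem}[\cite{Chv79}]\label{thm:greedy}
Let $Y_1,\dots,Y_m\subseteq V$ and let $y\ge0$ satisfy $\sum_{v\in Y_i}y_v\ge1$ for all $i$. The greedy algorithm finds a set meeting every $Y_i$ of cost at most $(1+\ln m)\sum_vc_vy_v$.
\end{theorem}

A Label Cover instance is a bipartite graph of \emph{variables} and \emph{constraints} (its edges) $\calE$, with a set of labels for each variable. A constraint $e=(u,v)$ carries a map $\varphi_e$. It is satisfied if $u$ receives a label $a$ and $v$ receives $\varphi_e(a)$.

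\begin{theorem}[\cite{ALM98,Raz98}]\label{thm:labelcover}
There is a constant $\gamma>0$ such that, for every $\nu\ge1$, a 3SAT formula of size $n$ can be mapped in time $n^{O(\nu)}$ to a Label Cover instance with at most $7^\nu$ labels per variable and the following property. If the formula is satisfiable, then some labeling satisfies all constraints. Otherwise no labeling satisfies more than a $2^{-\gamma\nu}$ fraction of them.
\end{theorem}

\section{Networks via Aggregation and Sparse Partitions}

This section proves Theorem~\ref{thm:reduction} by analyzing Algorithm~\ref{alg:main}. We write $S=S_r$, so that $J\le r^S<rJ$. The set $A_j$ holds the class-$j$ pairs that are still active.

\begin{algorithm}[h]
\caption{\texttt{Aggregate-Partition-Repeat}}\label{alg:main}
\DontPrintSemicolon
\KwIn{An aggregation and an integer $2\le r\le J$.}
\KwOut{A subgraph $H$.}
\BlankLine
Set $H=H_0$, and let $A_j$ be the set of pairs of class $j$.\;
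\For{rounds $h=r^S,r^{S-1},\dots,r$}{
 \For{each $j$ with $A_j\neq\emptyset$}{
  For each terminal $a$ of a pair in $A_j$, buy $R_h(a)$ and let $f(a)$ be the portal of $N_j$ nearest to $a$ in $H$.\;
  Form a multigraph on $N_j$ in which each $p\in A_j$ is an edge $\{f(s_p),f(t_p)\}$ of weight $L_p$.\;
  Apply Lemma~\ref{lem:star} to it, and buy $P_p$ for every $p\in F$.\;
  \For{each weight $L$}{
   Let $\Gamma_L$ consist of the busy parts of $\calP_L$ and the weight-$L$ edges between them.\;
   Apply Lemma~\ref{lem:ball} to $\Gamma_L$ with $\tau=2^{h/r}$, and buy $P_p$ for every tree edge $p$.\;
   \emph{Keep} one edge of $\Gamma_L$ between each two adjacent clusters.\;
  }
  Replace $A_j$ by the set of kept pairs.\;
 }
}
Buy $P_p$ for every pair $p$ that is still active, and \Return $H$.\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
The algorithm clearly runs in polynomial time. We bound the cost first and the distances second.

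\begin{claim}\label{clm:count}
At the start of round $h$ we have $|A_j|\le2^{h+1}|N_j|$. After the last round, $|A_j|\le4|N_j|$.
\end{claim}
\begin{proof}
If class $j$ is nonempty then so is $N_j$, by the additive error property. So in the first round $|A_j|\le k\le2^h\le2^{h}|N_j|$. In round $h$ there are at most $2|N_j|$ busy parts over all weights. By Lemma~\ref{lem:ball}, at most $2\tau|N_j|=2^{h/r+1}|N_j|$ pairs are kept. This is the bound required for round $h/r$, and it equals $4|N_j|$ when $h=r$.
\end{proof}

By Claim~\ref{clm:count}, the ramps of class $j$ in round $h$ cost at most
\[
2\cdot2^{h+1}|N_j|\cdot2^{j-h+1}\theta=8\cdot2^j\theta|N_j|.
\]
The round also buys at most $|N_j|$ paths for $F$ and at most $2|N_j|$ paths for tree edges, each of cost at most $2^j\theta$. Summing over $j$, a round costs at most $11B$. The subgraph $H_0$ costs at most $B$, and the last line costs at most $4B$. Hence $c(H)\le(11S+5)B$.

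From now on $H$ denotes the final output. Let $\lambda=114\,r\log(2k)$.

\begin{claim}\label{clm:detour}
Let $p$ be active at the start of a round. Then either $d_H(s_p,t_p)\le\lambda L_p$, or the round keeps a pair $p'$ with $L_{p'}=L_p$ and $d_H(s_p,t_p)\le2\lambda L_p+d_H(s_{p'},t_{p'})$.
\end{claim}
\begin{proof}
Let the round be $h$, let $j$ be the class of $p$, and let $L=L_p$. Every terminal $a$ of a pair $p''\in A_j$ has $d_H(a,f(a))\le9hL_{p''}$. So if $P_{p''}$ is bought in this round, the two ends of the edge $p''$ are within $(18h+1)L_{p''}\le19hL_{p''}$ of each other in $H$. By Lemma~\ref{lem:star}, any two portals in one part of $\calP_L$ are then within $19hL$.

Regard each part of $\calP_L$ that is not busy as a cluster by itself. Since $|N_j|\le2k$, every cluster tree has depth at most $\alpha:=\log_\tau(2k)=r\log(2k)/h$. Two portals in one cluster are joined through at most $2\alpha$ tree edges and $2\alpha+1$ parts, so they are within $(4\alpha+1)\cdot19hL$. Now take two terminals of pairs in $A_j$ with bound $L$, whose portals lie in the same cluster. Their distance is at most
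\[
(4\alpha+2)\cdot19hL=\bigl(76\,r\log(2k)+38h\bigr)L\le\lambda L,
\]
because $h<rJ\le r\log(2k)$.

If $f(s_p)$ and $f(t_p)$ lie in one cluster, this gives the first alternative. Otherwise $p$ is an edge of $\Gamma_L$ between two clusters, and some pair $p'$ between the same two clusters is kept. Each terminal of $p$ is within $\lambda L$ of the terminal of $p'$ on its side, which gives the second alternative.
\end{proof}

A pair $p'$ that survives all rounds has $d_H(s_{p'},t_{p'})\le L_{p'}$. Applying Claim~\ref{clm:detour} once per round gives $d_H(s_p,t_p)\le(2\lambda S+1)L_p$ for every pair with a class. The other pairs are already served by $H_0$.
\end{proof}

\section{Aggregation from Fractional Solutions}

This section proves Theorem~\ref{thm:agg}. If $Z=0$, then every path in the fractional solution is free, and we take $H_0$ to be their union. Otherwise we scale the costs so that $Z=k$, and we take $\theta=1$.

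\subsection{Classes and Moats}

Let $P_p$ be a cheapest path in the support of the distribution of $p$. A random path from this distribution has expected cost at most $Z$, so $c(P_p)\le k$. If $c(P_p)\le1$, call $p$ \emph{cheap}. We will put $P_p$ into $H_0$, and we ignore cheap pairs until then.

Every other pair receives the class $j=\lceil\log c(P_p)\rceil\in\{1,\dots,J\}$. All paths in its support then cost more than $2^{j-1}$. A terminal $a$ inherits the class $j(a)$ and the bound $L_a$ of its pair.

Fix a terminal $a$ and a \emph{level} $i$ with $1\le i\le j(a)$. Follow a random path of its pair, starting from $a$, and stop at the first vertex where the accumulated cost exceeds $2^{i-1}$. Call this prefix \emph{light} if its last vertex costs at most $2^{i-1}$. A light prefix has cost in $(2^{i-1},2^i]$. We define the \emph{moat} $M_i(a)$ by cases.
\begin{itemize}
\item \textbf{Light Moats:} If the prefix is light with probability at least $1/2$, then $M_i(a)$ is the set of all vertices on light prefixes.
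\item \textbf{Hub Moats:} Otherwise let $Y_i(a)$ be the set of last vertices of the prefixes that are not light. These vertices cost more than $2^{i-1}$, and $\sum_{v\in Y_i(a)}x_v\ge1/2$. There are at most $2kJ$ such sets over all $a$ and $i$. By Theorem~\ref{thm:greedy} with $y=2x$, we find one set $W$ that meets all of them and has $c(W)=O(k\log k)$. We let $M_i(a)$ consist of a single vertex of $W\cap Y_i(a)$.
\end{itemize}
In both cases the following holds.
\begin{equation}\label{eq:moat}
\text{Each $v\in M_i(a)$ is reached from $a$ by a path of length $\le L_a$ and cost $\le2^i$ outside $W$.}
\end{equation}

\subsection{Portals and Links}

For each level $i$, scan the terminals of class at least $i$ in nondecreasing order of $L_a$. Add $a$ to $N_i$ if $M_i(a)$ is disjoint from the level-$i$ moats of the terminals already in $N_i$.

Every scanned terminal $a$ thus has a portal $\pi_i(a)\in N_i$, possibly $a$ itself, whose moat meets $M_i(a)$ and whose bound is at most $L_a$. By \eqref{eq:moat}, there is a walk from $a$ to $\pi_i(a)$ of length at most $2L_a$ and cost at most $2^{i+1}$ outside $W$. We call it the \emph{level-$i$ link} of $a$.

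\begin{lemma}\label{lem:packing}
$\Phi:=\sum_{i=1}^J2^i|N_i|\le4kJ+4c(W)=O(k\log k)$.
\end{lemma}
\begin{proof}
For a light moat, $\sum_{v\in M_i(a)}c_vx_v$ is at least the expected cost of the prefix, counted only when it is light. This is at least $\frac12\cdot2^{i-1}$. The moats of $N_i$ are disjoint, so at most $4k/2^i$ of them are light. The remaining ones are distinct vertices of $W$, each of cost more than $2^{i-1}$. A vertex $v\in W$ therefore contributes at most $\sum_{i:\,2^{i-1}<c_v}2^i\le4c_v$ to $\Phi$ over all levels.
\end{proof}

\subsection{Climbing Between Levels}

We cannot afford the links of all terminals. The next lemma buys a few of them, so that a terminal can move up one level by following a leader with the same bound and no smaller class.

\begin{lemma}\label{lem:ladder}
For each level $i<J$, one can buy links of total cost at most $18\cdot2^i(|N_i|+|N_{i+1}|)$ outside $W$ so that the following holds. Every terminal $a$ with $j(a)>i$ has a terminal $a^*=\nxt_i(a)$ with $L_{a^*}=L_a$ and $j(a^*)\ge j(a)$, such that $\pi_i(a)$ and $\pi_{i+1}(a^*)$ are within distance $8L_a$ in the bought subgraph.
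\end{lemma}
\begin{proof}
Form a multigraph on $N_i\cup N_{i+1}$ in which each terminal $a$ with $j(a)>i$ is an edge $\{\pi_i(a),\pi_{i+1}(a)\}$ of weight $L_a$. Buying this edge means buying the links of $a$ at levels $i$ and $i+1$. That costs at most $6\cdot2^i$ outside $W$, and it joins the two ends by a walk of length at most $4L_a$.

Apply Lemma~\ref{lem:star} and buy the edges of $F$. Any two portals in one part of $\calP_L$ are now within distance $4L$.

For each weight $L$ and each part $U\in\calP_L$, consider the terminals $a$ with $L_a=L$, $j(a)>i$ and $\pi_i(a)\in U$. If there are any, let $a^*$ be one of largest class, and set $\nxt_i(a)=a^*$ for all of them. If $\pi_{i+1}(a^*)\in U$, it is already within $4L$ of each $\pi_i(a)$. Otherwise $U$ is busy. In that case we buy the edge of $a^*$, which brings $\pi_{i+1}(a^*)$ within $8L$ of each $\pi_i(a)$.

We bought $F$ and at most one edge per busy part, which is at most $3(|N_i|+|N_{i+1}|)$ edges in total.
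\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:agg}]
Let $H_0$ consist of the following:
\begin{itemize}
\item all terminals, of cost at most $k$, since their vertices have $x_v\ge1$;
\item the paths of the cheap pairs, of cost at most $k$;
\item the set $W$;
\item the level-$1$ links of all terminals with a class, of cost at most $8k$ outside $W$;
\item the links bought by Lemma~\ref{lem:ladder} at all levels, of cost at most $27\Phi$ outside $W$.
\end{itemize}
By Lemma~\ref{lem:packing}, both $c(H_0)$ and $\Phi$ are $O(k\log k)=O(Z\log k)$. This is the budget property. The class property holds by construction.

For the additive error, fix a terminal $a$ of class $j$ and an integer $h\ge2$. Let $i_0=\max\{1,j-h\}$, and let the ramp $R_h(a)$ be the level-$i_0$ link of $a$. If $i_0=1$, the ramp lies in $H_0$. Otherwise it costs at most $2^{j-h+1}$ outside $W$.

Put $a_{i_0}=a$ and $a_{i+1}=\nxt_i(a_i)$ for $i_0\le i<j$. This is well defined, since every $a_i$ has class at least $j$. Every $a_i$ also has bound $L_a$. The ramp leads from $a$ to $\pi_{i_0}(a_{i_0})$ in length at most $2L_a$. By Lemma~\ref{lem:ladder}, $H_0$ leads from $\pi_i(a_i)$ to $\pi_{i+1}(a_{i+1})$ in length at most $8L_a$. So $a$ reaches $\pi_j(a_j)\in N_j$ in length at most $(2+8h)L_a\le9hL_a$.
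\end{proof}

\section{Combining the Reduction and the Aggregation}

Both algorithmic theorems use the \emph{flow relaxation}. It has a variable $x_v\ge0$ for each vertex and, for each pair $p$, a unit $s_p$--$t_p$ flow that puts at most $x_v$ on each vertex $v$, endpoints included. Let $\bar L_p$ be the total length of this flow. The relaxation has polynomial size. Each flow decomposes into polynomially many paths of average length at most $\bar L_p$.

By Markov's inequality, for any positive $L\ge2\bar L_p$ at least half of the flow of $p$ uses paths of length at most $L$. Conditioning on these paths and doubling $x$ gives the following.
\begin{equation}\label{eq:markov}
\text{For any positive bounds $L_p\ge2\bar L_p$, we obtain a fractional solution of cost $2\textstyle\sum_vc_vx_v$.}
\end{equation}

\subsection{Length-Constrained Steiner Forest}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
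Round every $L_p$ up to a power of $5$. The fractional solution remains valid, and the bounds grow by a factor of at most $5$. Now apply Theorem~\ref{thm:agg} and then Theorem~\ref{thm:reduction}.

If no fractional solution is given, minimize $\sum_vc_vx_v$ over the flow relaxation subject to $\bar L_p\le L_p$. The minimum is at most the cost of an optimal solution. Then use \eqref{eq:markov} with the bounds $2L_p$.
\end{proof}

\subsection{Buy-at-Bulk}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Minimize $\sum_vc_vx_v+\sum_p\delta_p\bar L_p$ over the flow relaxation. Its value $Z^*$ is at most the optimum. If $Z^*=0$, output one flow path for each pair. Otherwise set
\[
L_p=2\bar L_p+\frac{Z^*}{k\delta_p},\qquad\text{so that}\qquad\sum_p\delta_pL_p\le3Z^*.
\]
By \eqref{eq:markov}, these bounds have a fractional solution of cost at most $2Z^*$. Theorem~\ref{thm:lc} with $r=2$ returns $H$ with
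\[
c(H)+\sum_p\delta_p\,d_H(s_p,t_p)\le O(\log k\log\log k)\cdot\Bigl(2Z^*+\sum_p\delta_pL_p\Bigr)=O(\log k\log\log k)\cdot Z^*.\qedhere
\]
\end{proof}

\section{Hardness of Approximation}

This section proves Theorem~\ref{thm:hard}. Here costs are on edges, and $n$ is the size of a 3SAT formula.

\subsection{The Construction}

Let $g=\max\{200,\lceil\log n\rceil\}$. Apply Theorem~\ref{thm:labelcover} with the least $\nu$ for which $2^{-\gamma\nu}\le2^{-12}g^{-4}$, so that $\nu=O(\log g)$. Set
\[
\sigma=\max\{7^\nu,g\},\quad q=\Bigl\lceil\frac{4\log\sigma}{\log g}\Bigr\rceil,\quad w=2q\sigma,\quad X=32g\,(8gw^2)^g,\quad M=X|\calE|.
\]
Then $\sigma=g^{O(1)}$ and $q=O(1)$, and $g^{-q}\le\sigma^{-4}$.

\paragraph*{Tolls.} For each variable $u$ and each of its labels $a$, create $X\deg(u)$ \emph{tolls} of \emph{type} $(u,a)$. A toll $z$ is an edge $z^-z^+$ on two new vertices, with cost $1$ and length $0$. There are at most $2\sigma M$ tolls.

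\paragraph*{Pairs and Routes.} For each constraint $e=(u,v)$, create $8gX$ pairs, each on two new vertices and with demand $1/(8g)$. This gives $k_0=8gM$ pairs in total.

Each pair $p$ of $e$ has one \emph{route} for every label $a$ of $u$. The route consists of a \emph{block} of $q$ \emph{slots} of type $(u,a)$, followed by a block of $q$ slots of type $(v,\varphi_e(a))$. A pair thus has at most $w$ slots. Every slot is filled independently with a uniformly random toll of its type. If the tolls of a route are $z_1,\dots,z_{2q}$, we add the edges
\[
s_pz_1^-,\quad z_1^+z_2^-,\quad\dots,\quad z_{2q}^+t_p,
\]
each of cost $0$ and length $1$. We call these \emph{$p$-edges}.

\paragraph*{Removing Short Cycles.} The \emph{incidence graph} is the bipartite multigraph on pairs and tolls with one edge for each slot. We delete every pair that lies on a cycle of this graph containing at most $g$ pairs, together with its edges. Two parallel edges count as a cycle, so a surviving pair uses each toll at most once.

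\subsection{Properties of the Random Instance}

Call a set of tolls \emph{thin} if it has at most $2gM$ elements and contains at most a $1/g$ fraction of the tolls of each type. A set \emph{contains} a block if it contains all tolls in the block's slots.

\begin{lemma}\label{lem:random}
With probability at least $2/3$, at most $k_0/4$ pairs are deleted and every thin set contains fewer than $gM$ blocks.
\end{lemma}
\begin{proof}
There are at most $8gX\deg(u)\cdot w$ slots of type $(u,a)$, and two such slots hold the same toll with probability $1/(X\deg(u))$. A cycle containing $m$ pairs requires $m$ such coincidences on disjoint pairs of slots, and these are independent.

To count these cycles through a fixed pair $p$, first choose two slots of $p$. For each further pair, choose an entering slot and a leaving slot. Summing the coincidence probabilities over the entering slot gives at most $8gw$, and there are at most $w$ leaving slots. The final coincidence has probability at most $1/X$. So the expected number of cycles through $p$ with at most $g$ pairs is at most
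\[
\sum_{m=1}^g\frac{w^2(8gw^2)^{m-1}}{X}\le\frac{2(8gw^2)^g}{X}\le\frac1{16}.
\]
By Markov's inequality, more than $k_0/4$ pairs are deleted with probability at most $1/4$.

Next fix a thin set. There are at most $16\sigma gM$ blocks, including those of deleted pairs. Each is contained in the set independently with probability at most $g^{-q}\le\sigma^{-4}$. So the set contains at least $gM$ blocks with probability at most
\[
\binom{16\sigma gM}{gM}\sigma^{-4gM}\le(16e\sigma^{-3})^{gM}.
\]
There are at most $(e\sigma/g)^{2gM}\le\sigma^{2gM}$ thin sets. Since $\sigma\ge200$, the union bound gives a failure probability of at most $(16e/\sigma)^{gM}\le1/12$.
\end{proof}

For a subgraph $H$ and a toll $z$, write $D(z)=d_H(z^-,z^+)$. Call $z$ \emph{open} if $D(z)\le g$. Tolls that belong to $H$ have $D(z)=0$.

\begin{lemma}\label{lem:bypass}
For every subgraph $H$ of the instance:
\begin{enumerate}
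\item if $d_H(s_p,t_p)\le g$, then all tolls on some route of $p$ are open;
\item if $z$ is open and does not belong to $H$, then $z$ lies in a block all of whose other tolls $z'$ have $D(z')<D(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be a simple path of length at most $g$ that contains a $p$-edge. The edges of $Q$ belong to at most $g$ pairs. Suppose that a subpath of $Q$ without $p$-edges joins an end of $z$ to an end of $z'$, where $p$ uses both tolls. Then $z=z'$. Otherwise the subpath would give a $z$--$z'$ walk in the incidence graph avoiding $p$, and hence a cycle containing $p$ and at most $g$ pairs in total.

Only $p$-edges touch $s_p$ and $t_p$, and each end of a toll used by $p$ touches exactly one $p$-edge. Hence:
\begin{quote}
$(\ast)$ If a $p$-edge of $Q$ arrives at an end of a toll, then the next $p$-edge of $Q$, if there is one, leaves from the other end of that toll.
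\end{quote}
The same holds when $Q$ is read backwards.

For the first part, let $Q$ be a shortest $s_p$--$t_p$ path in $H$. Its first and last edges are $p$-edges. By $(\ast)$, its $p$-edges are those of a single route, in order. So the two ends of each toll on that route are joined by a subpath of $Q$.

For the second part, let $Q$ be a shortest path in $H$ from $z^+$ to $z^-$. Its first edge is a $p$-edge for some pair $p$ that uses $z$. The last $p$-edge of $Q$ cannot arrive at $s_p$ or $t_p$, so it arrives at an end of a toll. By the first paragraph this toll is $z$. Since $Q$ is simple, that edge arrives at $z^-$ and is the last edge of $Q$.

Now apply $(\ast)$ forwards from the first edge and backwards from the last edge. This shows that every other toll on the route of $p$ through $z$ has its ends joined by a subpath of $Q$. Such a subpath omits the first edge of $Q$, so it is strictly shorter than $Q$.
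\end{proof}

\subsection{Completeness and Soundness}

\begin{lemma}\label{lem:yes}
If the formula is satisfiable, then some subgraph of cost $2M$ has $d_H(s_p,t_p)\le2q+1$ for all $p$.
\end{lemma}
\begin{proof}
Take a labeling that satisfies all constraints. Buy all edges of cost $0$, and all tolls whose type agrees with the labeling. These tolls number $X\sum_u\deg(u)=2M$, and they complete one route of every pair.
\end{proof}

\begin{lemma}\label{lem:no}
Suppose that the formula is unsatisfiable and the event of Lemma~\ref{lem:random} holds. Then every subgraph $H$ of cost at most $gM$ leaves at least $k_0/2$ pairs at distance more than $g$.
\end{lemma}
\begin{proof}
Sort the open tolls by $D$, breaking ties arbitrarily. Call a type $(u,a)$ \emph{heavy} if it has at least $X\deg(u)/g$ open tolls. Let $\Psi$ consist of the first $X\deg(u)/g$ open tolls of each heavy type $(u,a)$, and all open tolls of every other type.

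We claim that $|\Psi|<2gM$. If not, the first $2gM$ elements of $\Psi$ form a thin set $\Psi'$, and at least $gM$ of them do not belong to $H$. By Lemma~\ref{lem:bypass}, each such $z$ lies in a block whose other tolls are open and precede $z$. Those tolls have the same type as $z$, so they lie in $\Psi'$ as well. These blocks are distinct, since $z$ is the last toll of its block in the order. Thus $\Psi'$ contains at least $gM$ blocks, a contradiction. It follows that $\Psi$ is thin, and so it contains fewer than $gM=k_0/8$ blocks.

Let $b_u$ be the number of heavy types of the variable $u$. From $\sum_ub_uX\deg(u)/g\le2gM$ we get
\[
\sum_{(u,v)\in\calE}(b_u+b_v)\le2g^2|\calE|.
\]
So at most $|\calE|/16$ constraints have $b_u+b_v>32g^2$.

Call a constraint $e=(u,v)$ \emph{covered} if $(u,a)$ and $(v,\varphi_e(a))$ are both heavy for some $a$. Give each variable a uniformly random heavy label, or an arbitrary label if it has none. A covered constraint with $b_u+b_v\le32g^2$ is satisfied with probability at least $1/(b_ub_v)\ge2^{-8}g^{-4}$. No labeling satisfies more than a $2^{-12}g^{-4}$ fraction of the constraints, so there are at most $|\calE|/16$ constraints of this kind. In total at most $|\calE|/8$ constraints are covered, and they account for at most $k_0/8$ pairs.

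Consider any other pair $p$ with $d_H(s_p,t_p)\le g$. By Lemma~\ref{lem:bypass}, it has a route all of whose tolls are open. One of the two blocks of this route has a type that is not heavy, so $\Psi$ contains that block. Hence there are fewer than $k_0/8$ such pairs.

At least $3k_0/4$ pairs survive the deletion, and at most $k_0/4$ of them are within distance $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
If the formula is satisfiable, Lemma~\ref{lem:yes} gives a buy-at-bulk solution of value at most $2M+(2q+1)k_0/(8g)=(2q+3)M$.

If it is not, then with probability at least $2/3$ Lemma~\ref{lem:no} applies. Every subgraph then either costs more than $gM$, or pays at least $\frac{k_0}{2}\cdot\frac{g}{8g}=gM/2$ for its distances. Since $q=O(1)$, the gap is $\Omega(g)$. The same two lemmas give a gap of $\Omega(g)$ in cost or in length for length-constrained Steiner forest with all bounds equal to $2q+1$.

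Finally, $|\calE|=n^{O(\log g)}$ and $X=g^{O(g)}$. So the size of the instance and the time to build it are $2^{O(g\log g)}=n^{O(\log\log n)}$. In particular $g=\Omega(\log k/\log\log k)$, and likewise with the number of vertices in place of $k$. For small enough $\epsilon$, an algorithm as in the theorem would therefore decide 3SAT in randomized time $n^{O(\log\log n)}$.
\end{proof}

\section{Conclusion and Future Directions}

We showed that the approximability of non-uniform multicommodity buy-at-bulk is $\log^{1\pm o(1)}k$, the lower bound being conditional on $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$. The algorithm alternates additive-error aggregation with sparse partitions, and halves the error in each round. Several questions remain.
\begin{enumerate}
\item \textbf{The Lower-Order Terms:} Our bounds differ by $O((\log\log k)^2)$ for edge costs and by $O(\log\log k)$ for vertex costs. The extra factor in the algorithm is the number of rounds. Is there an $O(\log k)$-approximation?
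\item \textbf{NP-Hardness:} Our reduction is randomized and slightly super-polynomial. Does Theorem~\ref{thm:hard} hold assuming only $\mathrm{P}\ne\mathrm{NP}$?
\item \textbf{Higher Connectivity:} We serve a discarded pair through a single kept pair, which creates single points of failure. Can the rounds be adapted to pairs that need several disjoint short paths?
\end{enumerate}

\end{document}
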